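\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\overline{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\oL}{\bar L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theoA}{Theorem A}
\numberwithin{equation}{section}

\title[Strict concavity in oriented percolation]{Strict Concavity of the Growth Rate of Open Paths in Oriented Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

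\begin{document}

\begin{abstract}
In supercritical oriented percolation on $\Z^d\times\N$, the number of open paths with slope $v$ grows at an exponential rate $\alpha(v)$. We prove that $\alpha$ is strictly concave, for every $d\ge1$ and every supercritical parameter. In particular, a uniformly chosen open path has zero speed. We also show that $\alpha$ stays away from $0$ at the boundary of the percolation cone. This answers three questions of Garet, Gou\'er\'e and Marchand. The proof compares two bounds on the upper fluctuations of the number of paths. Planting bypasses on a random Cantor set of times shows that they grow polynomially, while a flat piece of $\alpha$ would forbid such growth.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection*{Introduction}
Choose uniformly one of the open paths of length $n$ that leave the origin in supercritical oriented percolation. Where does it end? Garet, Gou\'er\'e and Marchand \cite{GGM} proved a quenched large deviation principle for its slope, governed by an even concave function $\alpha$. This does not locate the endpoint, because $\alpha$ might be constant on a segment through $0$. They asked whether $0$ is the only maximizer of $\alpha$, whether $\alpha$ is strictly concave, and whether $\alpha$ vanishes at the boundary of its domain.

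The first two questions are forms of the problem of flat pieces in the limit shapes of random growth models. We answer all three, in every dimension and throughout the supercritical phase.

\subsection*{The model and its growth rate}
Let $d\ge1$. The sites are the points of $\Z^d\times\Z$, and there is an edge from $(z,t-1)$ to $(z+s,t)$ whenever $\|s\|_1\le1$. The edges ending at time $t$ form \emph{layer} $t$. Under $\P$, edges are open independently with probability $p$. We assume $p_c<p<1$, so that the origin percolates with probability $\varrho>0$. We write $\Pb$ for $\P$ conditioned on this event.

Let $\mu$ be the norm given by the shape theorem, and let $\cU=\{v\in\R^d:\mu(v)<1\}$. Denote by $N_{A,n}$ the number of open paths from the origin to $A\times\{n\}$, and set $N_n=N_{\Z^d,n}$.

\begin{theoA}[{\cite[Theorem 1.2]{GGM}}]
There is an even concave function $\alpha:\cU\to(0,\log(p(2d+1))]$ such that, for every closed ball $A\subset\cU$, $\Pb$-almost surely, $\frac1n\log N_{nA,n}\to\sup_A\alpha$.
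\end{theoA}

The function $\alpha$ is called $\tilde\alpha_p$ in \cite{GGM}.

\subsection*{Main results and previous results}

\begin{theorem}\label{main}
For every $d\ge1$ and $p\in(p_c,1)$, the function $\alpha$ is strictly concave on $\cU$. In particular, $\alpha(v)<\alpha(0)$ for $v\ne0$.
\end{theorem}

\begin{coro}\label{lln}
For every $\eps>0$, $\Pb$-almost surely,
$$\limsup_{n\to\infty}\frac1n\log\frac{N_{\{\|z\|_1\ge\eps n\},n}}{N_n}<0 .$$
\end{coro}

\begin{theorem}\label{bord}
For every $d\ge1$ and $p\in(p_c,1)$, we have $\inf_{\cU}\alpha>0$.
\end{theorem}

Here is the earlier work closest to these statements.
\begin{itemize}
\item Counting open paths is the zero-temperature limit of a directed polymer \cite{FJ2}. Strict convexity of the polymer rate function near $0$ is Open Problem 9.3 in \cite{Co}. It has been obtained inside the weak disorder phase \cite{FJ1,Ju}, by comparison with the annealed model. Such a comparison is not available when $N_n$ is exponentially smaller than its mean, which does happen in the supercritical phase \cite{La}.
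\item Strict convexity and differentiability of the limit shape of planar first-passage percolation with exponential weights are proved in the recent preprint \cite{OA}. Differentiability for the planar corner growth model with general weights is proved in \cite{JRS}. Both works use planarity.
\item Exponential lower bounds on the number of maximal paths in last-passage percolation are proved in \cite{DKNPS}. Our proof of Theorem \ref{bord} is a short variant of the multi-valued map argument used there.
\end{itemize}

Several ideas in the proof of Theorem \ref{main} have precedents. A flat piece lets paths choose cheaply among independent regions, as in the proofs of the scaling relation \cite{Ch,AD}. Parallel trials followed by an auxiliary oriented percolation appear in \cite{OA,JRS}. Gaining entropy from the time at which a favourable event occurs is central in \cite{JL}. Our use of convex hulls is inspired by \cite{Al}, and our fractional moment bounds by \cite{CV}.

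\subsection*{Open questions}
\begin{itemize}
\item Is $\alpha(0)-\alpha(v)$ of order $|v|^2$ near $0$? Our proof gives no modulus of concavity.
\item Does the slope of $\alpha$ blow up at the boundary of $\cU$?
\end{itemize}

\subsection*{Organization of the paper}
Section \ref{prelim} introduces a scale $\sigma(L)$ that measures the upper fluctuations of the logarithm of a tilted number of paths of length $L$. In Section \ref{plant} we prove that $\sigma(L)$ grows at least polynomially, unless the tilted growth rate equals the annealed one. In Section \ref{routes} we assume that $\alpha$ has a flat piece and build cheap ways of moving along it. In Section \ref{proofmain} we show that these are incompatible with polynomial growth. Section \ref{proofbord} proves Theorem \ref{bord}.

\subsection*{Notation}
A \emph{move} is a vector $x=(z,t)\in\Z^{d+1}$, and $t=t(x)$ is its \emph{duration}. We write $N(y,y')$ for the number of open paths from $y$ to $y'$. Constants $c,C$ are positive and may change from line to line. Auxiliary letters are local to Section \ref{plant}, to Sections \ref{routes}--\ref{proofmain}, and to Section \ref{proofbord}.

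\section{Preliminary results}\label{prelim}

\subsection{Connections in the supercritical phase}
We use two known estimates from \cite{Du,GM}, which are stated for our model in \cite[Section 2.1]{GGM}. First, the extinction time $\tau$ of the cluster of the origin satisfies
\begin{equation}\label{tau}
\P(n\le\tau<\infty)\le Ce^{-cn}.
\end{equation}
Second, for each $\eps>0$, the following holds with $\Pb$-probability at least $1-C_\eps e^{-c_\eps n}$:
\begin{equation}\label{shape}
\parbox{0.8\textwidth}{every site $(z,n)$ reached from the origin has $\mu(z)\le(1+\eps)n$; every site $(z,n)$ with $\mu(z)\le(1-\eps)n$ that is reached from $\Z^d\times\{0\}$ is reached from the origin.}
\end{equation}

\begin{lemm}\label{connect}
Let $\eps>0$, $1\le r\le t$ and $\mu(z)\le(1-\eps)t$. The probability that an open path of length $r$ leaves the origin, another one enters $(z,t)$, and yet $N(0,(z,t))=0$, is at most $C_\eps e^{-c_\eps r}$. In particular, $\P(N(0,(z,t))>0)\ge\varrho^2/2$ for large $t$.
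\end{lemm}
\begin{proof}
Apply \eqref{tau} forwards and backwards in time, and then \eqref{shape}. For the last claim, take $r=\lfloor t/2\rfloor$.
\end{proof}

\subsection{Tilted counts and fractional moments}
For $h\in\R^d$, let $\Lambda(h)=\sup_{v\in\cU}(\alpha(v)+h\cdot v)$. We will prove that the convex function $\Lambda$ is differentiable.

Fix $h$. If $y'-y=(z,t)$, give each path from $y$ to $y'$ the \emph{weight} $e^{h\cdot z-\Lambda(h)t}$. Let $Z(y,y')$ be the total weight of the open paths, and let $Y=\log Z$. Write $Z(x)=Z(0,x)$, $Y(x)=Y(0,x)$ and $Z_n=\sum_{t(x)=n}Z(x)$. By Theorem A,
\begin{equation}\label{lower}
\liminf_{n\to\infty}\tfrac1n\log Z_n\ge0\qquad\Pb\text{-almost surely.}
\end{equation}
For $\theta\in(0,1]$ and $L\ge1$, set
$$m_\theta(x)=\E Z(x)^\theta,\qquad\Phi(\theta)=\sup_{t(x)\ge1}\frac{\log m_\theta(x)}{t(x)},\qquad\sigma(L)=\inf\{s\ge1:L\Phi(1/s)\le1\}.$$
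Concatenation of paths gives $m_\theta(x+x')\ge m_\theta(x)m_\theta(x')$. Jensen's inequality gives $\Phi(a\theta)\le a\Phi(\theta)$ for $a\le1$. Thus $\sigma$ is nondecreasing, and $\sigma(aL)\le a\sigma(L)$ for $a\ge1$.

\begin{lemm}\label{upper}
For every $h$, $\limsup_{\theta\to0}\Phi(\theta)/\theta\le0$. Consequently $\sigma(L)=o(L)$, and $\P(Z_n\ge e^{\eps n})$ decays exponentially for every $\eps>0$.
\end{lemm}
\begin{proof}
Fix $\eps>0$. Let $X_\ell$ be the maximum of $\sum_{z'}Z((z,0),(z',\ell))$ over $\|z\|_\infty\le\ell$. We first show that $\P(X_\ell\ge e^{\eps\ell})\to0$.

Suppose not, and fix a small $\eps'>0$. By a union bound and translation invariance, the following has probability bounded below along a subsequence: there are $y=(z,0)$ with $\|z\|_\infty\le\eps'\ell$ and $y'=(z',\ell)$ such that $Z(y,y')\ge e^{\eps\ell/2}$. By \eqref{tau} and \eqref{shape}, we may also require $\mu(z'-z)\le(1+\eps')\ell$.

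Let $o=(0,-\lceil A\eps'\ell\rceil)$, where $A$ is large in terms of $\mu$. By Lemma \ref{connect} and independence, $o$ is connected to $y$ with conditional probability at least $\varrho^2/2$. In that case $Z(o,y')\ge e^{\eps\ell/4}$, and the slope of $y'-o$ lies in a fixed compact subset of $\cU$. Cover this subset by small balls. Theorem A and \eqref{tau} show that the probability of this event tends to $0$, a contradiction.

Now tile $\Z^d$ by cubes of side $\ell$, and record the cube visited at each multiple of $\ell$. This gives $\E Z_{k\ell}^\theta\le(3^d\,\E X_\ell^\theta)^k$. Take $\theta=d\log3/(\eps\ell)$. As $X_\ell\le e^{C\ell}$, we have $\E X_\ell^\theta\le e^{\eps\theta\ell}+o(1)$. So $\Phi(\theta)\le3\eps\theta$ for large $\ell$, and the same then holds for all smaller $\theta$.
\end{proof}

\section{Polynomial growth of the upper fluctuations}\label{plant}

A first moment bound shows that $\Lambda(h)\le\Lambda_{\rm ann}(h):=\log\sum_{\|s\|_1\le1}pe^{h\cdot s}$.

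\begin{prop}\label{poly}
If $\Lambda(h)<\Lambda_{\rm ann}(h)$, there is $\chi\in(0,1/3)$ such that $\sigma(L)\ge L^{3\chi}$ for all large $L$.
\end{prop}

Since $\sigma$ is monotone, it suffices to prove that, for $L$ in a geometric sequence,
\begin{equation}\label{goal}
L\Phi(\theta)\ge c\,\theta L^{c}-C\log L\qquad\text{for all }\theta\in(0,1].
\end{equation}

\subsection{The environment seen from a typical path}
Sample the environment under $\P(\cdot\mid Z_n>0)$. Then sample an open path $\gamma$ of length $n$ with probability $\nu_n(\gamma)$ proportional to its weight. Let $\eta_t$ consist of the step $s_t=\gamma_t-\gamma_{t-1}$ and of layer $t$ translated by $-\gamma_{t-1}$. Let $\Q_n$ be the law of $(\eta_{T+t})_{t\in\Z}$, where $T$ is uniform in $\{1,\dots,n\}$ and the path is extended arbitrarily outside $[0,n]$.

Choose a subsequence along which $\Q_n$ converges weakly to a stationary law $\Q$, and along which the \emph{overlap} $\frac1n\sum_e\E[\nu_n(e\in\gamma)^2\mid Z_n>0]$ converges. We write $\E_\Q$ for expectation under $\Q$, including any auxiliary randomness, and we set $\gamma_0=0$.

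For an interval $I=(a,b]$, let $N_I$ and $Y_I$ be the values of $N$ and $Y$ between $(\gamma_a,a)$ and $(\gamma_b,b)$. Let $\nu_I$ be the uniform law on the open paths between these two sites. Let $\cF(a,b,b')$ be generated by the steps in $(a,b]$ and by the layers in $(a,b']$, seen from $\gamma_b$. We define:
\begin{itemize}
\item $J(w)$, the mean relative entropy with respect to $\P$ of the law of the layers $(0,w]$ given $\eta_{\le0}$;
\item $H(w)$, the entropy of $\gamma_w$ given $\cF(-\infty,0,w)$;
\item $\cI(w)$, the mutual information between $\eta_{(0,w]}$ and $\eta_{\le0}$.
\end{itemize}
These three functions are nondecreasing. The entropy inequality gives, for any event $E$ depending on the layers $(0,w]$,
\begin{equation}\label{entr}
\Q(E)\le\frac{J(w)+\log2}{\log(1/\P(E))}.
\end{equation}

\begin{lemm}\label{Q}
\begin{enumerate}
\item[a.] Given $(\eta_t)_{t\notin I}$, the layers in $I=(a,b]$ seen from $\gamma_a$, and $\gamma_b-\gamma_a$, the path on $I$ has law $\nu_I$.
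\item[b.] $J(w)+H(w)+\cI(w)\le C\log(2w)$.
\item[c.] $\E_\Q Y_{(0,w]}\ge-C\log(2w)$.
\item[d.] $\Q(\|\gamma_w\|_1=w)\to0$ as $w\to\infty$.
\end{enumerate}
\end{lemm}
\begin{proof}
Property a.\ is local and holds at finite $n$.

For b.\ and c., work at finite $n$. Let $\mathcal T$ record the positions of $\gamma$ at the times of one residue class modulo $w$. It takes at most $V=(2w+1)^{d(n/w+2)}$ values. So the mean relative entropy of the environment given $\mathcal T$ is at most $\log(V/\varrho)$.

By the chain rule and convexity, this quantity dominates a sum over the blocks of length $w$. Each term is the relative entropy of a block given the earlier layers and the position at which $\gamma$ enters it. Conditioning also on the earlier path changes nothing, by a. Average over the residue classes, and use convexity and lower semicontinuity of relative entropy. We get $J(w)\le d\log(2w+1)$.

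The same bound is clear for $H$. By a., $\cI(w)$ is the information between $\eta_{\le0}$ and the pair formed by the layers $(0,w]$ and $\gamma_w$. Hence $\cI(w)\le J(w)+d\log(2w+1)$.

Next, the sum of the $Y_I$ over the blocks equals $\log Z_n+\log\nu_n(\mathcal T)$, up to $O(w)$. Its mean is at least $-o(n)-\log V$, by \eqref{tau}, \eqref{lower} and Fatou's lemma. This gives c.

For d., let $x=(z,w)$ with $\|z\|_1=w$. Choose signs $u_i$ such that $u\cdot z=w$. All paths to $x$ use only the steps $u_ie_i$, and one of these steps, $s^*$, is used at least $w/d$ times. Consider the paths whose steps are $0$ or the $u_ie_i$. Project them by the map $(z',t)\mapsto(z'+(t-u\cdot z')s^*,t)$, which turns the step $0$ into $s^*$ and preserves the other steps.

If each edge were given the state of its projection, the paths that project to $x$ would have total weight at least $Z(x)(1+e^{-|h|})^{w/d}$. A weighted average of independent copies of a variable is smaller, in the convex order, than a single copy. Replacing the pulled-back states by independent ones, layer by layer, therefore increases the moment of order $\theta\le 1$. Thus
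$$m_\theta(x)(1+e^{-|h|})^{\theta w/d}\le\E Z_w^\theta\le(2w+1)^de^{w\Phi(\theta)}.$$
Take $\theta$ small and use Lemma \ref{upper}. We find that, outside an event of exponentially small $\P$-probability, $Y(x)\le-cw$ for all such $x$, and $Y(x)\le\eps w$ for all $x$ of duration $w$. By \eqref{entr}, the exceptional event has vanishing $\Q$-probability. Since $|Y_{(0,w]}|\le Cw$ and $\eps$ is arbitrary, c.\ implies d.
\end{proof}

\subsection{Vanishing overlap}

\begin{lemm}\label{dust}
If the overlap tends to $0$ and $\Lambda(h)<\Lambda_{\rm ann}(h)$, then \eqref{goal} holds.
\end{lemm}
\begin{proof}
Let $\nu^e$ be the value of $\nu_n(e\in\gamma)$ when $e$ is made open. For $e\notin\gamma$, the odds that $e$ is open, given $\gamma$ and all other edges, are $\frac p{1-p}(1-\nu^e)$. Moreover $\P(\nu^e\ge\eps)\le(p\eps^2)^{-1}\E[\nu_n(e\in\gamma)^2;Z_n>0]$. So the maximum of $\nu^e$ over a typical layer tends to $0$ in probability. Under $\Q$, given the path, the edges off the path are therefore independent with parameter $p$.

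By Lemma \ref{Q}a., the law of the steps is then invariant under replacing a finite stretch by another one with the same sum. By de Finetti's theorem, the steps are i.i.d.\ given a random law $\kappa$, and the invariance still holds given $\kappa$. In particular, $\kappa(s)\kappa(-s)=\kappa(0)^2$ for every $s$. If $\kappa(0)=0$, then $\|\gamma_w\|_1=w$ for all $w$, which Lemma \ref{Q}d.\ excludes. Hence $\kappa$ has full support. Set
$$S_L=\sum_{t=1}^L\log\frac{p\,e^{h\cdot s_t-\Lambda(h)}}{\kappa(s_t)},\qquad x=(\gamma_L,L).$$
All paths to $x$ are equally likely given $\kappa$, so $\log m_1(x)=S_L+\log\Q(\gamma_L\mid\kappa)$. Given $x$, the environment has density $Z(x)/m_1(x)$. This has two consequences.

First, $\E_\Q Y_{(0,L]}\le\E_\Q S_L+C\log L$ by Lemma \ref{Q}b. So $\E_\Q S_1\ge0$ by Lemma \ref{Q}c. Second, $Y_{(0,L]}\ge S_L-C\log L$ with probability tending to $1$.

If $S_1=0$ almost surely, summing over the steps gives $\Lambda(h)=\Lambda_{\rm ann}(h)$. So this is not the case. The law of large numbers or the central limit theorem, applied given $\kappa$, now yields $\Q(Y_{(0,L]}\ge c\sqrt L)\ge c$ for large $L$. By \eqref{entr}, $\P(Z_L\ge e^{c\sqrt L})\ge L^{-C}$, which implies \eqref{goal}.
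\end{proof}

For the rest of the section, we assume that the limiting overlap is positive.

\subsection{Planting bypasses}
From now on, intervals have even endpoints. An even time $t$ is \emph{free} if some site at time $t+1$, with all its edges closed, is a neighbour of both $(\gamma_t,t)$ and $(\gamma_{t+2},t+2)$. To \emph{plant} at a free time, we open these two edges for the first such site. At other times, planting does nothing.

Planting at a free time $t$ raises the number of open paths from $(\gamma_t,t)$ to $(\gamma_{t+2},t+2)$ from some $k_t\in[1,2d]$ to $k_t+1$. It affects no other pair of sites at times $t$ and $t+2$. We set $k_t=\infty$ if $t$ is not free.

Let $A$ be a set of even times such that $(t,t+2]\subset I$ for all $t\in A$. Let $\eta^A$ be the configuration obtained by planting at these times, and let $g_I(A)=\log N_I(\eta^A)-\log N_I(\eta)$. Let $F_t$ be the event that a path sampled from $\nu_I$ agrees with $\gamma$ at times $t$ and $t+2$. Then
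\begin{equation}\label{expand}
e^{g_I(A)}=\nu_I\Big(\prod_{t\in A}(1+\mathbf 1_{F_t}/k_t)\Big).
\end{equation}
By Jensen's inequality,
\begin{equation}\label{gain}
g_I(A)\ge c\sum_{t\in A}\zeta_t,\qquad\text{where }\zeta_t=\nu_I(F_t)\mathbf 1_{\{t\text{ is free}\}}\in[0,1].
\end{equation}

\begin{lemm}\label{zeta}
There is $c_0>0$ such that $\E_\Q\zeta_t\ge c_0$ whenever $(t,t+2]\subset I$.
\end{lemm}
\begin{proof}
Call a path $\beta$ of two steps \emph{flexible} if its endpoints have another common neighbour. This fails only if its two steps are equal and nonzero.

Work at finite $n$. Let $\mathcal S$ be the event that none of the two-step pieces of $\gamma$ in $[t,t+k]$ is flexible. For each site $y$ at time $t$, a bounded number of flexible paths cover the event $\{y\in\gamma\}\setminus\mathcal S$. Hence
$$\sum_y\nu_n(y\in\gamma)^2\le\nu_n(\mathcal S)+C_k\Big(\sum_\beta\nu_n(\beta\subset\gamma)^2\Big)^{1/2},$$
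where $\beta$ runs over the flexible paths in $[t,t+k]$. Average over $t$, and fix $k$ large using Lemma \ref{Q}d. As the overlap is positive, the expected sum of $\nu_n(\beta\subset\gamma)^2$ over all flexible $\beta$ is at least $cn$.

Closing all the edges at another midpoint of $\beta$ does not decrease $\nu_n(\beta\subset\gamma)$. So the bound persists, with a smaller $c$, if we require such a midpoint to be isolated.

Finally, $\nu_I$ is a conditional law of $\gamma$, so Jensen's inequality lets us replace $\nu_n$ by $\nu_I$. The resulting sum at time $t$ is a lower bound for the mean of $\zeta_t$. Since $\zeta_t$ is a local function, we can pass to the limit.
\end{proof}

\begin{lemm}\label{overhead}
Let $I\subset I'$. There is $\xi\ge0$ with $\E_\Q\xi\le2$ such that $g_{I'}(A)\le g_I(A)+\xi$ for all $A$ in $I$. This remains true if $g_{I'}$ is computed after a first planting to the left of $I$, chosen using only the configuration to the left of $I$ and independent randomness.
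\end{lemm}
\begin{proof}
First extend $I=(a,b]$ to the left only. Let $\tilde\nu$ be the uniform law for the extended interval, after the first planting if there is one. For $a\le s\le b$, let $\rho_s$ be the ratio of the probabilities of visiting $(\gamma_s,s)$ under $\tilde\nu$ and under $\nu_I$.

The two laws have the same forward transitions on $I$. By Lemma \ref{Q}a., $\rho_s$ is therefore a nonnegative supermartingale as $s$ decreases, with $\rho_b=1$. So $\xi_1=\log\max_s\rho_s$ has mean at most $1$.

Now expand the product in \eqref{expand}. The term indexed by a nonempty set $A'\subset A$ is multiplied by $\rho_{\min A'}$ when $\nu_I$ is replaced by $\tilde\nu$. Hence $g$ increases by at most $\xi_1$.

Extension to the right is symmetric. In the general case, extend first to the right and then to the left.
\end{proof}

Let $\mathsf m_I$ be the product of counting measure on the steps in $I$ and of $\P$ on the layers in $I$, restricted to configurations in which the path is open. Let $\mathsf n_I=\mathsf m_I/N_I$. Under $\mathsf n_I$, the displacement follows counting measure, the layers follow $\P$, and the path follows $\nu_I$.

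A \emph{planting scheme} on $I$ is a random pair $(A,\Gamma)$, with $\Gamma\in\R$, whose law $\mathbf P_\eta$ depends only on $\eta_I$, and such that
\begin{equation}\label{kraft}
\sum_\eta\frac{\P(\eta)}{\P(\eta')}\,\mathbf E_\eta\big[e^\Gamma;\ \eta^A=\eta'\big]\le1\qquad\text{for every }\eta'.
\end{equation}
The sum is finite, and the ratio involves only the edges at which $\eta$ and $\eta'$ differ. The \emph{cost} of an outcome is $\iota=g_I(A)-\Gamma$. By \eqref{kraft}, for every $\phi\ge0$,
\begin{equation}\label{kraft2}
\int\mathbf E_\eta\big[e^{-\iota}\phi(\eta^A)\big]\,d\mathsf n_I\le\int\phi\,d\mathsf n_I.
\end{equation}
We will build a scheme on an interval of length $L$ that plants $L^c$ useful bypasses at cost $O(\log L)$.

\subsection{The recursion}
Fix a large integer $M$ and set $L_k=2(M+3)^k$. An interval of \emph{level} $k+1$ has length $L_{k+1}$, and it splits into $M+3$ intervals of level $k$. Its \emph{children} are those numbered $2,\dots,M+1$. A scheme of level $k+1$ will plant only inside its children.

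For $k\ge1$, put $I=(0,L_k]$ and $u=L_{k-1}$. Let $f$ be the density of $\eta_I$ with respect to $\mathsf n_I$, under $\Q$ and given $\eta_{(-u,0]}$. The next lemma says that $f$ hardly depends on the part of $I$ where we plant.

\begin{lemm}\label{rigid}
There is a function $\Theta$ of $\eta_{(-u,u]}$ and $\eta_{(L_k-2u,L_k]}$ such that $D_k=\E_\Q|\log(f/\Theta)|$ satisfies $\sum_{k\le K}D_k\le C_MK$.
\end{lemm}
\begin{proof}
Write $L=L_k$. Let $f_w$ be the density of the layers $(0,w]$ given $\eta_{(-u,0]}$. Let $P$, $P'$ and $P''$ be the conditional probabilities of the realized endpoint $\gamma_L$, seen from the last known position of the path, given respectively
$$\cF(-u,0,L),\qquad\cF(L-2u,L-u,L),\qquad\cF(-\infty,L-u,L).$$
Lemma \ref{Q}a.\ gives $f=f_LP$. We take $\Theta=f_uP'$.

Each of $f_L/f_u$, $P''/P$ and $P''/P'$ is a likelihood ratio. So the mean of the modulus of its logarithm exceeds the mean of its logarithm by at most $2$. By convexity, $\E_\Q\log(f_L/f_u)\le J(L)-J(u)$.

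By the chain rule, the entropy of $\gamma_w$ given $\cF(-u,0,w)$ exceeds $H(w)$ by at most the mutual information between $\eta_{(0,w]}$ and $\eta_{\le-u}$ given $\eta_{(-u,0]}$. This information equals $\cI(w+u)-\cI(u)$. Taking $w=L$ and $w=u$, we get
$$D_k\le J(L)-J(u)+H(L)-H(u)+2\big(\cI(L_{k+1})-\cI(u)\big)+6.$$
Sum over $k$ and use Lemma \ref{Q}b.
\end{proof}

Fix $B\ge\log M$, to be chosen later. Let $G=\{|\log(f/\Theta)|\le B\}$, with $G=\varnothing$ at level $0$. Given a scheme of level $k$, call an outcome \emph{cheap} if $\iota<3B$. Call it \emph{visible} if $\iota\ge3B$ and $\eta\in G$.

Let $j(\eta')\in[0,1]$ be the sum in \eqref{kraft}, restricted to visible outcomes. It depends only on $\eta'_{(-u,L_k]}$. Let $\mathsf r$ be the product of the law of $\eta_{(-u,0]}$ and of $\mathsf n_I$. Planting does not change $\Theta$, so
$$\E_\Q[j;G]\le e^B\!\int j\Theta\,d\mathsf r=e^B\!\int\Theta\,\mathbf E_\eta[e^{-\iota};\text{visible}]\,d\mathsf r\le e^{-2B}\!\int_G\Theta\,d\mathsf r\le e^{-B}.$$
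Therefore, for $k\ge1$,
\begin{equation}\label{test}
\E_\Q j\le e^{-B}+D_k/B.
\end{equation}

We now define the schemes. At level $0$, plant at the only available time, and let $\Gamma$ be a constant small enough for \eqref{kraft} to hold.

At level $k+1$, pick two children $i,i'$ independently and uniformly. Run the schemes of level $k$ in them independently, with outcomes $(A,\Gamma)$ and $(A',\Gamma')$. Let $S=\sum_lj_l(\eta)$, where $j_l$ is the function $j$ of child $l$. The output is given by the first rule that applies.
\begin{enumerate}
\item[(D)] If $i\ne i'$ and both outcomes are cheap, output $(A\cup A',\ \Gamma+\Gamma'-\log3)$.
\item[(V)] If the first outcome is visible, output $(A,\ \Gamma-\log3+\log\frac M{1+S})$.
\item[(N)] Otherwise, output $(A,\ \Gamma-\log3)$.
\end{enumerate}
Each rule contributes at most $1/3$ to \eqref{kraft}. For (N) this is clear, and for (D) the sum over preimages factorizes. For (V), planting in child $i$ does not change $j_l$ for $l\ne i$. So $1+S(\eta)\ge\sum_lj_l(\eta')$, and the contribution is at most $\frac13\sum_ij_i(\eta')/\sum_lj_l(\eta')$.

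\begin{proof}[Proof of Proposition \ref{poly}]
Run the scheme of level $K$ on $I=(0,L]$, where $L=L_K$, and let $A$ be its output. Following the first choices down to level $0$ gives a chain of nested intervals, independent of $\eta$, which ends at a time $t^*$. Let $\zeta=\zeta_{t^*}$, and let $n_D$ be the number of uses of (D) along the chain. We claim that
\begin{equation}\label{many}
\E_\Q\sum_{t\in A}\zeta_t=\E_\Q\big[\zeta\,2^{n_D}\big].
\end{equation}
Indeed, given $\eta$, this identity holds with any function of $(A,\Gamma)$ inserted on both sides. This follows by induction on the level, because rule (D) is symmetric in the two children.

Let $\iota_k$ be the positive part of the cost at level $k$ of the chain. Say that step $k<K$ is:
\begin{itemize}
\item \emph{cheap} if $\iota_k<3B$;
\item \emph{good} if the outcome at level $k$ is visible and $S\le1$;
\item \emph{bad} if the configuration at level $k$ is not in $G$, or if $S>1$.
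\end{itemize}
Every step is of at least one of these kinds. By Lemma \ref{overhead}, there are $\xi_k\ge0$ with mean at most $6$ such that
\begin{equation}\label{rec}
\iota_{k+1}\le\iota_k+\log6+\xi_k+3B\,\mathbf 1_{\{\text{(D) is used}\}}-(\log M)\,\mathbf 1_{\{k\text{ is good}\}}.
\end{equation}
As $\iota_0$ is bounded, for large $K$ we obtain $\E_\Q\iota_K\le CK$ and
$$(\log M)\,\E_\Q[\zeta\,n_{\rm good}]\le9K+3B\,\E_\Q[\zeta\,n_D].$$

Put $\eps=c_0/4$. Choose $M\ge2/\eps$ with $9/\log M\le\eps$. By stationarity, Lemma \ref{rigid} and \eqref{test}, we can then choose $B$ so that $\E_\Q n_{\rm bad}\le\eps K$ for large $K$.

At step $k$, let $q_k$ be the probability that a uniformly chosen child gives a cheap outcome, given $\eta$ and the parent interval. The event that step $k$ is cheap and $q_k\le\eps$ has probability at most $\eps$. If step $k$ is cheap and $q_k>\eps$, the independent second choice triggers (D) with probability at least $\eps-1/M\ge\eps/2$. Hence
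$$\E_\Q[\zeta\,n_{\rm cheap}]\le\eps K+\tfrac2\eps\,\E_\Q[\zeta\,n_D].$$
By Lemma \ref{zeta}, $\E_\Q\zeta\ge4\eps$. Adding the three bounds gives $\E_\Q[\zeta\,n_D]\ge cK$. Jensen's inequality, \eqref{many} and \eqref{gain} then give $\E_\Q g_I(A)\ge cL^c$.

Let $f_0$ be the density of $\eta_I$ with respect to $\mathsf n_I$ under $\Q$. Then $\E_\Q\log f_0\le J(L)$. By \eqref{kraft2},
$$(2L+1)^de^{L\Phi(\theta)}\ge\int e^{\theta Y_I}d\mathsf n_I\ge\E_\Q\exp\big(\theta Y_I+\theta g_I(A)-\iota_K-\log f_0\big).$$
Jensen's inequality and Lemma \ref{Q} now give \eqref{goal}.
\end{proof}

\section{Routes along a flat piece}\label{routes}

In this section and the next, we assume that $\Lambda$ is not differentiable at $h$. A convex function is differentiable wherever it touches a smooth majorant. So $\Lambda(h)<\Lambda_{\rm ann}(h)$, and Proposition \ref{poly} provides an exponent $\chi$.

There is a linear form $\pi(z,t)=e\cdot z-e_0t$ such that
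\begin{equation}\label{kink}
|s|\le\Lambda(h+se)-\Lambda(h)-se_0=|s|+o(s)\qquad\text{as }s\to0.
\end{equation}
The inequality on the left holds for all real $s$. By considering near-maximizers for $\Lambda(h\pm se)$, we find, for every $\eps>0$ and each sign, a slope $v\in\cU$ with
\begin{equation}\label{dirs}
|\pi(v,1)\mp1|\le\eps,\qquad\alpha(v)+h\cdot v\ge\Lambda(h)-\eps.
\end{equation}
Lemma \ref{upper}, applied at $h\pm se$, gives for every $\eps>0$ constants $\vartheta,c_\eps>0$ with
\begin{equation}\label{fast}
m_\vartheta(x)\le\exp\big(-c_\eps(|\pi(x)|-(1+\eps)t(x))\big).
\end{equation}
These facts are symmetric under $\pi\mapsto-\pi$, so the statements below also hold in mirror form. Constants $c,C$ depend only on $d,p,h,\pi$ and $\chi$.

\subsection{Routes}
Fix a very large $\oL$, and set $r=\lceil\log^2\oL\rceil$ and $L_0=r^4$. A site is \emph{forward alive} if an open path of length $r$ leaves it, and \emph{backward alive} if such a path enters it. The \emph{blob} of $y$ is $y+[-r^2,r^2]^d\times\{0\}$. A blob is \emph{good} if it contains a site that is alive in both directions. This fails with probability at most $e^{-cr}$.

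For $t(y'-y)\ge r^3$, let $\hat Y(y,y')$ be the minimum of $Y(u,u')$ over forward alive $u$ in the blob of $y$ and backward alive $u'$ in the blob of $y'$. If the blob of $y'$ is good, then $\hat Y(y,y'')\ge\hat Y(y,y')+\hat Y(y',y'')$.

A move $x$ is a \emph{route} of \emph{value} $a$ (or \emph{cost} $-a$) and \emph{risk} $\eta$ if there is an event of probability at least $1-\eta$ on which $\hat Y(0,x)\ge a$ and the blobs of $0$ and $x$ are good. This event must depend only on times in $[-r,t(x)+r]$. The route has \emph{width} $W$ for the slope $\beta$ if $x$, and the edges on which the event depends, lie in $\{|\pi-\beta t|\le W\}$.

Values, risks and widths add when routes are added. A route of duration $t$ may always be taken to have width $C_\pi t$ for slope $1$, where $C_\pi\ge1$ is a constant.

\begin{lemm}\label{basic}
The following hold when $\oL$ is large.
\begin{enumerate}
\item[a.] Every move of duration $t\ge r^3$ whose slope $z/t$ lies in a fixed compact subset of $\cU$ is a route of cost $Ct$ and risk $\oL^{-10}$.
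\item[b.] Fix $\eps>0$. For $\oL^{\chi/2}\le\ell\le\oL$ and each sign, there is a route of cost $\eps\ell$ and risk $\eps$, with duration in $[\ell/4,\ell]$ and $|\pi/t\mp1|\le\eps$.
\end{enumerate}
\end{lemm}
\begin{proof}
Part a.\ follows from Lemma \ref{connect} and a union bound.

For b., take $\eps'\ll\eps$, and take $v$ as in \eqref{dirs} for $\eps'$. Let $n=\lfloor\ell/2\rfloor$ and $m=\lfloor\eps'\ell\rfloor$. Consider $k$ sites at time $m$, close to the time axis and spaced $3r$ apart. Except with probability $(1-\varrho^2)^k$, one of them, $y$, is alive in both directions.

Apply \eqref{tau} and Theorem A, at length $n+r$, to each of the $k$ sites. With probability tending to $1$, we get $Z(y,y')\ge e^{-C\eps'\ell}$ for some forward alive $y'$ at time $m+n$ whose position is within $\eps'^2\ell$ of $nv$. By Lemma \ref{connect} and a union bound, with probability tending to $1$, $y$ and $y'$ are connected to all the relevant alive sites in the blobs of $0$ and of $(\lfloor nv\rfloor,n+2m)$.
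\end{proof}

\begin{lemm}[Parallel trials]\label{trials}
Let $x$ be a route of value $a$, risk $1-q$ and width $W$ for a slope $\beta\in[0,2]$. Let $b$ be a route of cost $a'$ and risk $\eta'$, with $\pi(b)\le-t(b)/2$ and $t(b)>4W$. Then $x+(K+1)b$ is a route of value $a-(K+1)a'$, risk $(1-q)^K+2K\eta'$ and width $CKt(b)$.
\end{lemm}
\begin{proof}
The translates of the event of $x$ by $b,2b,\dots,Kb$ depend on disjoint sets of edges. It suffices that one of them occurs, together with the events of $b$ translated by $jb$ and by $x+(j+1)b$, for $0\le j<K$.
\end{proof}

\begin{lemm}[Network]\label{net}
There is $\eta_0>0$ with the following property. Let $g,b$ be routes with values $a,a'$ and risks at most $50\eta_0$. Assume that $\pi(g)\ge0$, $\pi(b)\le-t(b)/2$ and $t(b)\le t(g)$, and that both routes have width $200C_\pi t(b)$ for slope $1$. Then, for every $n\ge1$, the move $n(2g+b)$ is a route of value $n(2a+a')$ and risk $1/2$. It has width $Ct(g)\log(2n)$ for its own slope $\pi/t$.
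\end{lemm}
\begin{proof}
Place the vertex $(i,j)\in\N^2$ at $ig+j(g+b)$. Declare an edge of $\N^2$ open when the corresponding translate of the event of $g$, or of $g+b$, occurs.

Consider the linear map $((\pi-t)/t(b),\,t/t(g))$. It sends $g$, $b$ and the regions supporting their events to a bounded set. The images of $g$ and $b$ have determinant at least $1/2$ in modulus. So the region of each edge meets the regions of a bounded number of other edges.

Restrict to $\{(i,j)\in[0,n]^2:|i-j|\le m\}$, where $m=2+\lceil\log n\rceil$. Suppose that no open oriented path joins $(0,0)$ to $(n,n)$ in this domain. Then a self-avoiding dual path crosses the domain from its upper left side to its lower right side, and each of its steps that increases $i-j$ crosses a closed edge. At least half of its steps are of this kind.

Such a dual path of length $k$ either has $k\ge m-2$, or starts within distance $k$ of $(0,0)$ or $(n,n)$. There are thus at most $C^k$ of them, and each occurs with probability at most $(100\eta_0)^{ck}$. The sum over $k$ is at most $1/2$ when $\eta_0$ is small.
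\end{proof}

\begin{lemm}[Gluing]\label{glue}
Let $Z^*(y,y')$ be the total weight of the open paths from $y$ to $y'$ that belong to some fixed family. Let $\mathcal S,\mathcal T$ be finite sets. Assume that every $y\in\mathcal S$, and every $x-y'$ with $y'\in\mathcal T$, is a route of cost $a$ and risk $\varrho^2/2$. Then there is an event of probability at least
$$\tfrac14\varrho^4\ \P\Big(\max_{y\in\mathcal S,\,y'\in\mathcal T}Z^*(y,y')\ge e^\beta\Big)$$
on which $Y(x)$ and $\hat Y(0,x)$ are both at least $\beta-2a$. It depends only on the variables $Z^*(y,y')$ and on the edges that determine $\hat Y(0,y)$ and $\hat Y(y',x)$.
\end{lemm}
\begin{proof}
Say that $y'\in\mathcal T$ is \emph{linked} if $\hat Y(y',x)\ge-a$, $y'$ is forward alive and $x$ is backward alive. This event has probability at least $\varrho^2/2$, and it depends only on layers after $t(y')$. Define linked sites $y\in\mathcal S$ symmetrically. Our event is that $Z^*(y,y')\ge e^\beta$ for some linked $y$ and $y'$.

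Reveal the layers forwards until a pair with $Z^*(y,y')\ge e^\beta$ is first completed. Its end is linked with conditional probability at least $\varrho^2/2$. Now start afresh, and reveal the layers backwards until such a pair with a linked end first appears. Its start is linked with conditional probability at least $\varrho^2/2$.
\end{proof}

\subsection{The cost of moving along the flat piece}
For $\ell\ge L_0$, let $\delta_0(\ell)$ be the infimum of the $a\ge1$ for which there are two routes $a^+,a^-$ of cost $a$ and risk $\eta_0$, with durations in $[\ell/4,\ell]$ and $\frac34\le\pm\pi(a^\pm)/t(a^\pm)\le2$. Set
$$\delta(L)=\sup_{L_0\le\ell\le L}\ \inf_{L_0\le\ell'\le\ell}\frac\ell{\ell'}\,\delta_0(\ell').$$
This function is nondecreasing, and $\delta(aL)\le a\delta(L)$ for $a\ge1$. By \eqref{dirs} and Lemma \ref{basic}, $\delta(L)\le CL$. Moreover $\delta(L)=o(L)$ as $\oL\to\infty$, uniformly for $c\oL^\chi\le L\le\oL$.

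The next lemma makes the risk as small as we wish.

\begin{lemm}\label{fan}
Let $L\le\oL$ and $\Delta\ge(L\oL)^{\chi/2}$. Assume that $\delta(\ell)\le\Delta(\ell/L)^{\chi/2}$ for $L_0\le\ell\le L$. Then, for $L_0\le u\le L$, $\oL^{-5}\le\eta\le1$ and each sign, there is a route with duration in $[u/2,u]$, with $\pm\pi\ge t/2$, of risk $\eta$ and of cost $C_1\eta^{-1}\Delta(u/L)^{\chi/2}$.
\end{lemm}
\begin{proof}
If $u\le\oL^{\chi/2}$ or $\eta\le1/u$, Lemma \ref{basic}a.\ is enough. Otherwise we use induction on $u$, and we treat the sign $+$. Let $K=\lceil\log_2(2/\eta)\rceil$ and $n_0=(C_2K)^{8/\chi}$, where $C_2$ is large.

By the definition of $\delta(u/n_0)$, there are routes $a^\pm$ at some scale $\ell'\le u/n_0$ with cost at most $2\ell'n_0\delta(u/n_0)/u$. Apply Lemma \ref{net} to $g=50a^+$ and $b=a^-$. We obtain a route with duration in $[0.6u,0.9u]$, slope in $[0.6,2]$ and risk $1/2$. Its width is $W=Cu\log(n_0)/n_0$, and its cost is at most $Cn_0\Delta(u/L)^{\chi/2}$.

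Now apply Lemma \ref{trials} with $K$ trials. Take for $b$ the route given by the induction hypothesis at scale $9W$, with sign $-$ and risk $\eta/(4K)$. For large $C_2$, the resulting route has the required duration, slope and risk. The copies of $b$ cost at most
$$8K^2(9W/u)^{\chi/2}\cdot C_1\eta^{-1}\Delta(u/L)^{\chi/2},$$
which is at most half of the allowed cost. Since $n_0\le C/\eta$, the other half covers the rest once $C_1$ is large.
\end{proof}

Adding such routes gives the same conclusion for $u=kL$, with $k\ge1$ fixed, at cost $Ck^2\Delta/\eta$.

\section{Proof of Theorem \ref{main}}\label{proofmain}

We continue to assume that $\Lambda$ is not differentiable at $h$. Let $D(L)=\max(\delta(L),\sigma(L),L_0)$. We will find a scale at which $\delta$ and $\sigma$ are both much smaller than $D$, which is absurd.

\subsection{Choice of the scale}
Fix parameters $\eps>0$ and $K_0\ge1$. Let $\cB$ be a symmetric convex body with $[-2,2]^{d+1}\subset\cB\subset[-L,L]^{d+1}$. Call $\cB$ \emph{admissible at scale $L$} if there is a move $o$ such that every lattice point of $o+\cB$ is a route of cost $D(L)$ and risk $\varrho^2/4$. We distinguish three types:
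\begin{itemize}
\item for type $\pm$, these routes have duration at most $L$, and $|\pm\pi-t|\le\eps L$ on $\cB$;
\item for type $0$, these routes have duration at most $K_0L$.
\end{itemize}
By Lemma \ref{basic}a., the cube $[-2,2]^{d+1}$ is admissible for $L\ge L_0$. Let $V_+(L)$, $V_-(L)$ and $V_0(L)$ be the suprema of the admissible volumes. They are nondecreasing and lie in $[1,(2L)^{d+1}]$.

Choose $L\in[L_0,\oL]$ at which
$$D(L)\,L^{-\chi}\,\big(V_+(L)V_-(L)V_0(L)\big)^{-\chi/(3d+3)}$$
is at least half of its supremum over this interval. Write $D=D(L)$. By Proposition \ref{poly}, the supremum is at least $\oL^\chi/2$. Hence
\begin{equation}\label{size}
D\ge\tfrac14(L\oL)^\chi,\qquad L\ge c\oL^\chi,\qquad D=o(L)\quad\text{as }\oL\to\infty.
\end{equation}
Since $D\le MD(L/M)$, the choice of $L$ also gives, for each type and for $L_0\le L/M\le L$,
\begin{equation}\label{peak}
D(L/M)\le2M^{-\chi}D,\qquad V(L)\le(2M)^{(3d+3)/\chi}\,V(L/M).
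\end{equation}
The constants here do not depend on $\eps$ or $K_0$. Lemma \ref{fan} applies with $\Delta=2D$. If $\delta(L)\le\eps_0D$ for some constant $\eps_0$, it also applies with $\Delta=\sqrt{2\eps_0}\,D$.

We treat the types $+$ and $0$ together; type $-$ is the mirror image of type $+$. Let $M$ be a large constant, and set
$$\ell=L/M,\qquad a=M^{-\chi/2}D,\qquad\theta=1/a.$$
By \eqref{peak}, $D(\ell)<a/2$, and so $\Phi(2\theta)\le1/\ell$. Let $\cB$ be admissible at scale $\ell$, with centre $o$ and volume at least $V(\ell)/2$. Below, the word \emph{small} refers to the following assumption:
\begin{itemize}
\item for type $+$, $\eps$ is small enough in terms of $M$ and of the indicated parameters;
\item for type $0$, $\delta(L)\le\eps_0D$, with $\eps_0$ small enough in terms of $M$, $K_0$ and the indicated parameters.
\end{itemize}
In all cases $\oL$ is taken large last.

\subsection{From likely events to routes}
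Consider a translation invariant family of paths of duration at most $L$. For type $+$, assume that the displacement from the starting point satisfies $|\pi-t|\le\eps L$ all along each path. Let $Z^*(y,y')$ be the weight of the open paths of the family, and let
$$X(x)=\max_{y\in\cB,\ y'\in x+\cB}Z^*(y,y').$$

\begin{lemm}\label{amplify}
Let $q,\eta\in(0,1/2)$, and assume smallness in terms of $q$ and $\eta$. There is a move $s$ such that $x+s$ is a route of value $\beta-Ca/\eta^2$ and risk $\eta$ whenever $\P(X(x)\ge e^\beta)\ge q$. The same holds with $\beta=0$ for every lattice point $x\in\cB$.

The duration of $s$ and the width of these routes for slope $1$ are at most $W$. Here $W=C\ell/\eta$ for type $+$, and $W=C(L/q+K_0\ell)/\eta$ for type $0$.
\end{lemm}
\begin{proof}
Let $K=\lceil1/q\rceil$. By Lemma \ref{fan}, choose a route $b$ with $\pi(b)\le-t(b)/2$ and risk $\varrho^2/(4K)$. Take its duration of order $C\eps L$ for type $+$, and of order $CL$ for type $0$. Then the translates of $X(x)$ by $o+kb$, for $1\le k\le K$, are independent. One of them is at least $e^\beta$ with probability at least $1/2$. By smallness, $(K+1)b$ costs at most $a$, and for type $+$ its duration is at most $\ell$.

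Apply Lemma \ref{glue} to the move $x'=x+2o+(K+1)b$, with
$$\mathcal S=\bigcup_{k=1}^K(o+kb+\cB),\qquad\mathcal T=x+\mathcal S.$$
We find that $x'$ is a route of value $\beta-4a$ and risk $1-\varrho^4/9$. Its width is $W'=C\ell$ for type $+$, and $W'=C(L/q+K_0\ell)$ for type $0$. If $x\in\cB$, the same is true with $\beta=0$, because $x'$ is then a sum of routes.

Finally, apply Lemma \ref{trials} with $K'=\lceil C\log(1/\eta)\rceil$ trials. Use a route from Lemma \ref{fan} at scale $9W'$, with risk $\eta/(4K')$. Its copies cost at most $Ca/\eta^2$. For type $+$ this is because $W'=C\ell$, and for type $0$ it follows from smallness.
\end{proof}

\begin{lemm}\label{moment}
Let $q\in(0,1/2)$, and assume smallness in terms of $q$. Then $\E X(x)^\theta\le C$ for all $x$. If moreover $\P(X(x)^\theta\ge q)<q$, then $\E X(x)^\theta\le Cq$.
\end{lemm}
\begin{proof}
Lemma \ref{glue}, with $\mathcal S=o+\cB$ and $\mathcal T=x+\mathcal S$, gives
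$$\E X(x)^{2\theta}\le C\,m_{2\theta}(x+2o)\le B.$$
Since $\Phi(2\theta)\le1/\ell$, we may take $B=Ce^{4M}$ for type $+$ and $B=Ce^{4K_0M}$ for type $0$, with $C\ge1$. Put $q'=q^2/B$. We claim that $\P(X(x)\ge e^{C_3a})<q'$ for a suitable constant $C_3$.

Suppose not. Lemma \ref{amplify}, with parameters $q'$ and $\eta_0$, gives a route $x+s$ of value $(C_3-C)a$ and width $W$. By Lemma \ref{fan}, there are routes $a^+$ and $b$, at scales $8W$ and $4W$, with signs $+$ and $-$, risk $\eta_0$ and cost at most $Ca$. Lemma \ref{net} applies to $g=x+s+a^+$ and $b$.

If $C_3$ is large, it follows that, for every $n$, with probability at least $1/2$, we have $Y\ge na$ between two sites in the blobs of $0$ and $n(2g+b)$. As $n\to\infty$, this contradicts Lemma \ref{upper}. The claim is proved.

By the Cauchy--Schwarz inequality, $\E[X^\theta;X\ge e^{C_3a}]\le\sqrt{q'B}=q$. Both assertions follow.
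\end{proof}

\subsection{Enlarging the body}
Let $n$ be the least integer with $(1+4^{-d-1})^n>2(2M)^{(3d+3)/\chi}$. It is of order $\log M$. Set
$$R=14n^2+14n,\quad L'=\lfloor L/(4R)\rfloor,\quad Q=(15\cdot7^n)^{d+1},\quad q=Q^{-2},\quad A=\log(1/q).$$
Given a symmetric convex body $\cK\supset\cB$, run a path until its displacement meets one of the following conditions. The first two are used only for type $+$.
\begin{itemize}
\item \emph{High}: $\pi-t>\eps L/(2A)$.
\item \emph{Low}: $\pi-t<-\eps L/2$.
\item \emph{Exit}: the displacement is outside $4\cK$.
\item \emph{Time}: $t=L'$.
\end{itemize}
The stopped path is a \emph{block}. Its \emph{kind} is the first condition of this list that it meets, and its displacement lies in $5\cK$. Write $X_{\rm high}$, $X_{\rm low}$, $X_{\rm exit}$ and $X_{\rm time}$ for the variables $X$ attached to the blocks of each kind.

\begin{lemm}\label{enlarge}
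Let $M$ be large. For type $0$, let $K_0$ be large in terms of $M$. Assume smallness. Then there is a body $\cK$ with $\cB\subset\cK\subset7^n\cB$ such that $\P(X_{\rm exit}(x)^\theta\ge q)<q$ for every $x$.
\end{lemm}
\begin{proof}
Start from $\cK_0=\cB$. If $\cK_{j-1}$ does not have the property, let $x_j$ be a move for which it fails, and let $\cK_j$ be the convex hull of $\cK_{j-1}$ and $\pm x_j$.

We have $x_j\in7\cK_{j-1}\setminus2\cK_{j-1}$. So $\cK_j\subset7\cK_{j-1}$. Also, $\frac34x_j+\frac14\cK_{j-1}$ lies in $\cK_j$ and is disjoint from $\cK_{j-1}$. Thus each step multiplies the volume by at least $1+4^{-d-1}$.

Suppose that $n$ steps are possible. We show that $\cK_n$ is admissible at scale $L$. By the choice of $n$, this contradicts \eqref{peak}.

A lattice point of $\rho\cK_j$ is the sum of $k_jx_j$, for an integer $|k_j|\le\rho$, and of a lattice point of $(\rho+6)\cK_{j-1}$. To see this, round the coefficient of $x_j$ towards $0$. Hence every lattice point of $\cK_n$ can be written as
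$$y=\sum_{j=1}^nk_jx_j+y_0,\qquad|k_j|\le7n,\quad y_0\in7n\cB.$$
Since $\cB\supset[-2,2]^{d+1}$, the point $y_0$ is a sum of $14n$ lattice points $y_i$ of $\cB$.

Apply Lemma \ref{amplify} with $q$ and $\eta=\varrho^2/(4R)$, and set $o'=7n\sum_jx_j+Rs$. Then $o'+y$ is a sum of $R$ routes. These are $7n+k_j$ copies of $x_j+s$ and $7n-k_j$ copies of $s$ for each $j$, together with the moves $y_i+s$.

The total risk is $\varrho^2/4$. The total cost is at most $C(\log M)^6a\le D$. The duration is at most $R(L'+2\ell+W)$. For large $M$, this is at most $L$ for type $+$. For type $0$ it is at most $K_0L$, provided $K_0\ge CR^2/q$.

Finally, the $x_j$ lie in $[-L,L]^{d+1}$, and for type $+$ they satisfy $|\pi-t|\le\eps L$. So $\cK_n$ is admissible.
\end{proof}

\subsection{Summing over blocks}
Fix the body $\cK$ of Lemma \ref{enlarge}, and let $\xi$ be a linear form on $\R^{d+1}$. For each kind $\tau$, let $\xi_\tau$ be the maximum of $\xi$ over the displacements of the blocks of that kind.

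\begin{lemm}\label{sum}
If $\ 2Q\sum_\tau e^{\xi_\tau}\sup_x\E X_\tau(x)^\theta<1$, then
$$\E\Big(\sup_k\sum_{t(x)=k}Z(x)e^{\xi(x)/\theta}\Big)^\theta<\infty.$$
\end{lemm}
\begin{proof}
Every path is a concatenation of blocks, followed by fewer than $L'$ steps. These last steps change the sum by a bounded factor. So it suffices to bound the moment of order $\theta$ of $G=\sum_{m\ge0}G_m$. Here $G_m$ is the total weight, multiplied by $e^{\xi/\theta}$, of the open paths from the origin that consist of exactly $m$ blocks.

The endpoints of the blocks can be chosen in at most $(2L+1)^{(d+1)m}$ ways. By \eqref{size}, $(2L+1)^{(d+1)\theta}\le2$. So $G_m^\theta$ is at most $2^m$ times the power $\theta$ of the largest contribution of a single sequence of endpoints.

Choose a maximal subset of $\Z^{d+1}$ that contains $0$ and has no nonzero difference in $\cB$. The translates of $\cB$ by its points cover $\Z^{d+1}$. Assign to each endpoint one of these translates. Consecutive centres differ by an element of $7\cK\subset7^{n+1}\cB$. Comparing volumes, each centre has at most $Q$ possible successors.

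It remains to show that, for a given sequence of centres and kinds, the expected maximum of the product is at most the product of the expected maxima. The blocks occupy successive time intervals. Let $F(t)$ be the best factor for a first block that ends by time $t$. Let $F'(t)$ be the best product for the remaining blocks, when they start at time $t$ or later. Then $F$ is nondecreasing, $F'$ is nonincreasing, and $F'(t)$ is independent of the layers up to time $t$. Therefore
$$\E\max_tF(t)F'(t)\le\sum_t\E[F(t)-F(t-1)]\,\E F'(t)\le\E F(\infty)\,\E F'(-\infty).$$
Induction on $m$ and summation of a geometric series complete the proof.
\end{proof}

\begin{prop}\label{small}
\begin{enumerate}
\item[a.] For every $\eps_0>0$, there is $\eps>0$ such that $\delta(L)\le\eps_0D$ for any $K_0$ and all large $\oL$.
\item[b.] There are $K_0$ and $\eps_0>0$ such that, for any $\eps$ and all large $\oL$, the bound $\delta(L)\le\eps_0D$ implies $\sigma(L)\le D/2$.
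\end{enumerate}
\end{prop}
\begin{proof}
a. Work with type $+$. Take $M$ large, and then $\eps$ small. By \eqref{fast} and a union bound, there is a fixed $\vartheta>0$ such that $\E X_{\rm high}^\vartheta\le e^{-c'L}$, with $c'$ independent of $\oL$. As $\theta\to0$ and $\theta L\to\infty$, Jensen's inequality gives $\sup_x\E X_{\rm high}(x)^\theta\to0$. Lemmas \ref{moment} and \ref{enlarge} give $\E X_{\rm low}^\theta\le C$ and $\E X_{\rm exit}^\theta\le Cq$.

Suppose that $\P(X_{\rm time}(x)^\theta\ge q)<q$ for all $x$. Then $\E X_{\rm time}^\theta\le Cq$ as well. Take
$$\xi=\frac{2A}{\eps L}(\pi-t)+\frac t{L'}.$$
We have $\xi_{\rm low}\le1-A$, and $\xi_\tau\le3$ for the other kinds. The quantity in Lemma \ref{sum} is at most $CQq$, which is less than $1$ for large $M$. So $\sum_{t(x)=k}Z(x)e^{\xi(x)/\theta}$ is almost surely bounded in $k$. But by \eqref{kink}, and by \eqref{lower} applied at $h+2Ae/(\eps L\theta)$, this sum grows at least at the exponential rate $1/(\theta L')$ under $\Pb$. This is a contradiction.

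Hence $\P(X_{\rm time}(x)^\theta\ge q)\ge q$ for some $x$. By Lemma \ref{amplify}, $x+s$ is a route of risk $\eta_0$ and cost at most $Ca\log M$. Its duration is $L'+O(\ell)$, and $|\pi-t|=O(\ell)$ at $x+s$. Since $\ell/L'\to0$ as $M\to\infty$, it can serve as $a^+$ in the definition of $\delta_0(2L')$. Type $-$ provides $a^-$ in the same way. Using \eqref{peak}, we get
$$\delta(L)\le\max\Big(\delta(2L'),\ \frac L{2L'}\,\delta_0(2L')\Big)\le C\max\big(R^{-\chi},\ (\log M)^3M^{-\chi/2}\big)D.$$
This is at most $\eps_0D$ when $M$ is large.

b. Work with type $0$. Take $M$ large, then $K_0$ large, and then $\eps_0$ small. Let $\xi=-At/L'$. Then $\xi_{\rm time}=-A$ and $\xi_{\rm exit}\le0$. By Lemmas \ref{moment} and \ref{enlarge}, the quantity in Lemma \ref{sum} is again at most $CQq<1$. Thus $m_\theta(x)e^{-At(x)/L'}$ is bounded in $x$. By supermultiplicativity, $\Phi(\theta)\le A/L'$. It follows that
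$$\sigma(L)\le aAL/L'\le C(\log M)^3M^{-\chi/2}D\le D/2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $K_0$ and $\eps_0\le1/2$ by Proposition \ref{small}b. Then choose $\eps$ by Proposition \ref{small}a., and finally take $\oL$ large. Each of $\delta(L)$, $\sigma(L)$ and $L_0$ is then at most $D/2$. This contradicts the definition of $D$. So $\Lambda$ is differentiable on $\R^d$.

Suppose that $\alpha$ is affine on a segment $[v_1,v_2]\subset\cU$. Let $-h$ be a supergradient of $\alpha$ at the midpoint. Both $v_1$ and $v_2$ maximize $\alpha(v)+h\cdot v$, so both are subgradients of $\Lambda$ at $h$. Hence $v_1=v_2$. The last assertion follows because $\alpha$ is even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lln}]
The function $\Lambda$ is even and differentiable. So $\Lambda(\pm se_i)<\Lambda(0)+s\eps/d$ for all $i$, when $s>0$ is small. By Lemma \ref{upper} and the Borel--Cantelli lemma, almost surely, the number of open paths of length $n$ whose endpoint satisfies $\pm z_i\ge\eps n/d$ is at most $\exp(n(\Lambda(\pm se_i)-s\eps/d)+o(n))$. By \eqref{lower}, $N_n\ge e^{n\Lambda(0)-o(n)}$ under $\Pb$.
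\end{proof}

\section{Proof of Theorem \ref{bord}}\label{proofbord}

Call a time $t$ \emph{flexible} for a path $\gamma$ if $(\gamma_t,t)$ and $(\gamma_{t+2},t+2)$ have a common neighbour off $\gamma$. A path is determined by its first step, its flexible times and one step for each of them. As $p<1$, a first moment bound gives $a>0$ such that, outside an event of exponentially small probability, every open path of length $n$ from the origin has at least $2an$ flexible times.

Fix a site $x$ at time $n$, and a small $\eps>0$. Let $E$ be the event that the above property holds and that $1\le N(0,x)\le e^{\eps n/4}$. Let $k=\lfloor\eps n\rfloor$.

For $\omega\in E$, fix an open path $\gamma$ to $x$, and at least $an$ of its flexible times that have the same parity. Choose any $k$ of these times. At each of them, pick a common neighbour off $\gamma$, open its two edges to and from $\gamma$, and close its other edges. This produces a configuration $\omega'$ with $\P(\omega')\ge C^{-k}\P(\omega)$, where only the finitely many relevant edges are considered.

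Replacing the new bypasses by the corresponding pieces of $\gamma$ maps the open paths of $\omega'$ to those of $\omega$, and this map is at most $2^k$ to one. So $\omega'$ has at most $m=2^ke^{\eps n/4}$ open paths to $x$.

We now count the preimages of $\omega'$. There are at most $m$ choices for $\gamma$, and two choices for the parity. If $\gamma$ has an open bypass at $j$ times of that parity, then $2^j\le m$. So there are at most $m$ choices for the modified times. There are at most $C^k$ choices for the modified sites and the former states of their edges. Hence
$$\P(E)\binom{\lceil an\rceil}k\le2\,e^{\eps n/2}C^k,$$
where $C$ does not depend on $\eps$.

The binomial coefficient is at least $(a/\eps)^k$. If $\eps\le a/(eC)$, then $\P(E)$ is exponentially small, uniformly in $x$. By the Borel--Cantelli lemma, almost surely, for all large $n$, every site at time $n$ that is reached from the origin is reached by more than $e^{\eps n/4}$ paths.

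Theorem A now gives $\sup_A\alpha\ge\eps/4$ for every closed ball $A\subset\cU$. Since $\alpha$ is continuous on $\cU$, we conclude that $\alpha\ge\eps/4$.\qed

\end{document}
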